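# Betti numbers of algebraic varieties in single exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that all Betti numbers of an arbitrary complex quasi-projective variety can be computed in single exponential time, and in polynomial space. This was known for smooth projective varieties. The proof adapts the filtered duality of Chen, Dirks and Olano to bound the pole order of primitives. By a separate argument we compute all mod 2 Betti numbers of an arbitrary real semialgebraic set in single exponential time.

## 1. Introduction

The input consists of $s$ polynomials in $n$ variables, of degree at most $d\ge2$, with integer coefficients of bit size at most $\tau$. Our algorithms are deterministic, and we count bit operations.

It is a long-standing problem to compute all Betti numbers of the real or complex set defined by such data in time single exponential in $n$; see [Ba08, Sc12, Sc19].

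### Previous results

- The best general bound is doubly exponential, $(sd)^{2^{O(n)}}$, by cylindrical decomposition [ScSh].
- Basu computes $b_0,\dots,b_\ell$ of a semialgebraic set in $(sd)^{n^{O(\ell)}}$ operations [Ba06]. Numerical algorithms are single exponential only on well-conditioned inputs [BCL].
- For $b_0$ of a real algebraic set, the best bounds are $(n^{\log n}d)^{O(n\log^2n)}$ [BR] and, probabilistically for smooth bounded sets, $(nd)^{O(n\log n)}$ [SaSc]. The expected bound is $d^{O(n)}$.
- Over $\mathbb C$, single exponential time and polynomial space were known for $b_0$ [BS], and for all Betti numbers of *smooth projective* varieties [Sc12]. The general problem is PSPACE-hard [Sc07]. The $\mathcal D$-module algorithms [OT, Wa] have no known single exponential bound.
- Effective generators of de Rham cohomology are known for hypersurface complements [DD] and smooth affine varieties [Sc19]. These results do not bound the relations among the generators.
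- Recent counting-hierarchy bounds [Me] concern feasibility, point counting and Euler characteristics, not individual Betti numbers.

### New results

**Theorem 1.** *All rational Betti numbers of $X=V(f_1,\dots,f_s)\subset\mathbb C^n$ can be computed in time $s^{O(n)}d^{O(n^2)}\tau^{O(1)}$. For a quasi-projective variety $V(f_1,\dots,f_r)\setminus V(f_{r+1},\dots,f_s)\subset\mathbb P^n(\mathbb C)$, the time is $(sd)^{n^{O(1)}}\tau^{O(1)}$. Both problems can also be solved in work space $(n\log(sd\tau))^{O(1)}$.*

There is no hypothesis on the singularities or on the equations. Together with [Sc07], this shows that computing Betti numbers of complex varieties is complete for polynomial space.

**Theorem 2.**

1. *All Betti numbers over $\mathbb F_2$ of a real algebraic set in $\mathbb R^n$ can be computed in time $d^{O(n)}(s\tau)^{O(1)}$. In particular, its connected components can be counted in this time.*
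2. *Let $S\subset\mathbb R^n$ be defined by a quantifier-free formula whose Boolean length, degrees and coefficient bit sizes are at most $L\ge 2$. All Betti numbers of $S$ over $\mathbb F_2$ can be computed in time $L^{n^{O(1)}}$.*

Theorem 2 gives the rational Betti numbers when the integral homology has no 2-torsion. We do not settle the problem with rational coefficients for general real sets.

### Method

Chen, Dirks and Olano [CDO] observe that the Ext filtration, which for a divisor is the pole order filtration, is dual to the infinitesimal filtration of the de Rham complex. Dualizing Bhatt's map to the Du Bois complex then gives a map *from* a Hodge-theoretic object *to* an elementary algebraic one. That map is identified by restricting it to a dense open set.

We apply this idea after twisting by an arbitrary divisor. We get maps in both directions, which interleave explicit complexes with complexes on a resolution of singularities. The shift depends only on the dimension, and the resolution is never computed. This proves Theorem 1 (§§2–3).

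Theorem 2 (§§4–5) uses Picard–Lefschetz theory and Smith theory instead. The action of conjugation on vanishing cycles was studied by A'Campo [AC]. Vassiliev [Va] tracks intersection matrices through deformations to classify real morsifications.

### Standard facts

**(Q)** Let $\Sigma\subset\mathbb R^\ell$ have empty interior and be the projection of the real zero set of one polynomial in $k+\ell$ variables, of degree $\le d$ and bit size $\le\tau$. Then $\Sigma$ lies in the zero set of a nonzero integer polynomial of degree $d^{O(k\ell)}$ and bit size $\tau d^{O(k\ell)}$. To see this, eliminate quantifiers [BPR, Thm. 14.16] and multiply the nonzero polynomials that occur.

**(F)** In a fixed number of variables, quantifier elimination, cylindrical decomposition and connected components are computable in polynomial time [ScSh, BPR].

**(N)** In a nested, topologically trivial one-parameter family of sets, the inclusions are homotopy equivalences.

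**(S)** Let $V_1\to V_2\to V_3\to V_4\to V_5$ be linear maps such that $V_1\to V_3$ and $V_3\to V_5$ are isomorphisms. Then the image of $V_2\to V_4$ is isomorphic to $V_3$, because $V_2\to V_3$ is onto and $V_3\to V_4$ is injective.

## 2. Interleaving by duality

We use the analytic topology. Let $Y$ be a complex manifold of dimension $N$, let $G$ be an effective divisor, and put $U=Y\setminus|G|$. Let $\pi:Y'\to Y$ be a proper map from a manifold that is an isomorphism over $U$, such that $E=\pi^{-1}|G|$ is a reduced simple normal crossing divisor. Write $j:U\to Y'$ for the inclusion.

For a divisor $\Delta$ supported on $|G|$, with coefficients of either sign, define complexes under the exterior derivative by
$$C(\Delta)^p=\Omega_Y^p(\Delta+pG),\qquad K(\Delta)^p=\Omega_{Y'}^p(\log E)(\pi^*\Delta).$$

**Proposition 3.** *In the derived category of sheaves of vector spaces on $Y$ there are morphisms*
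$$R\pi_*K(\Delta)\xrightarrow{\ \mathrm{tr}\ }C(\Delta)\xrightarrow{\ \pi^*\ }R\pi_*K(\Delta+NG)$$
*that are the identity over $U$. The composite $\mathrm{tr}\circ\pi^*:C(\Delta)\to C(\Delta+NG)$ is the inclusion.*

*Proof.* The second morphism is pull-back of forms, which is defined because $p\le N$. To construct the first, write $C=C(\Delta)$ and $K=K(\Delta)$, and put
$$C^\vee=C(-\Delta-NG),\qquad K^\vee=\Omega^\bullet_{Y'}(\log E)(-\pi^*\Delta-E).$$
For $\mathcal L=C$ or $K$, the wedge product $\mathcal L^p\times(\mathcal L^\vee)^q\to\Omega^{p+q}$ takes values in holomorphic forms. It is a perfect pairing when $p+q=N$.

Pull-back sends $(C^\vee)^q=\Omega^q_Y(-\Delta-(N-q)G)$ into $(K^\vee)^q$. For $q<N$ this follows from $\pi^*G\ge E$. For $q=N$ it follows from $\Omega^N_{Y'}=\Omega^N_{Y'}(\log E)(-E)$. We now dualize this map.

Let $\mathcal A(\mathcal L)$ be the total complex of smooth $(0,q)$-forms with values in $\mathcal L^p$. Let $\mathcal T(\mathcal L)$ be the corresponding complex of currents. Its sections of degree $k$ over an open set $W$ are the continuous functionals on $\Gamma_c(W,\mathcal A(\mathcal L^\vee)^{2N-k})$. Its differential is $(-1)^{k+1}$ times the transpose of the exterior derivative.

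The map $\alpha\mapsto\int\alpha\wedge(\cdot)$ is a morphism $\mathcal A(\mathcal L)\to\mathcal T(\mathcal L)$ by Stokes' theorem, since the wedge products involved are smooth forms. For each $p$, both Dolbeault complexes resolve the vector bundle $\mathcal L^p$, by the Dolbeault–Grothendieck lemma for forms and currents. Hence $\mathcal A(\mathcal L)$ and $\mathcal T(\mathcal L)$ are fine resolutions of $\mathcal L$.

Since $\pi$ is proper, pull-back gives continuous chain maps
$$\Gamma_c(W,\mathcal A(C^\vee))\to\Gamma_c(\pi^{-1}W,\mathcal A(K^\vee)).$$
Their transposes define $\mathrm{tr}:\pi_*\mathcal T(K)\to\mathcal T(C)$, which is the identity over $U$. The last assertion is the change of variables formula $\int_{Y'}\pi^*\alpha\wedge\pi^*\beta=\int_Y\alpha\wedge\beta$. ∎

For $\Delta=0$, the complex $C^\vee$ is a step of the infinitesimal filtration along $G$, and $R\pi_*K^\vee$ is the Du Bois complex of the pair $(Y,|G|)$. This is the case corresponding to [CDO].

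**Lemma 4.** *Let $E_-$ be the support of the negative part of $\pi^*\Delta$. There is an exact triangle*
$$K(\Delta)\to Rj_*\mathbb C\to(Rj_*\mathbb C)|_{E_-}\xrightarrow{+1}.$$

*Proof.* Near a point of $Y'$, write $E=\{z_1\cdots z_l=0\}$ and $K(\Delta)=z_1^{-\nu_1}\cdots z_l^{-\nu_l}\Omega^\bullet(\log E)$. The Lie derivative along $z_i\partial_{z_i}$ is null-homotopic by Cartan's formula. On monomial logarithmic forms its eigenvalues are integers $\ge-\nu_i$. If some $\nu_i<0$, it is invertible on the stalk, so the stalk is acyclic.

Suppose all $\nu_i\ge0$. Lowering a positive $\nu_i$ by one gives a subcomplex with acyclic quotient, since the Lie derivative acts on the quotient by $-\nu_i$. So we may take all $\nu_i=0$, and then $\Omega^\bullet(\log E)\simeq Rj_*\mathbb C$ [De, 3.1.8]. ∎

The following consequence shows how Proposition 3 controls relations.

**Corollary 5.** *Let $G$ be a nonzero effective divisor on $\mathbb P^n$, and let $k\ge p\ge1$. If $\omega\in H^0(\Omega^p(kG))$ is exact on $\mathbb P^n\setminus|G|$, then it has a primitive in $H^0(\Omega^{p-1}((k+n-1)G))$.*

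*Proof.* Take $\Delta=(k-p)G$. By Lemma 4, the class of $\omega$ vanishes in $\mathbb H^p(K(\Delta+nG))=H^p(U)$. By Proposition 3, it vanishes in $\mathbb H^p(C(\Delta+nG))$. By Bott vanishing, global sections compute this last group. ∎

## 3. Complex varieties

In this section cohomology has complex coefficients.

### 3.1. Reduction to $n+1$ affine equations

Put $g_t=\sum_i t^if_i$. An irreducible variety not contained in $X$ lies in $V(g_t)$ for fewer than $s$ positive integers $t$. By Bézout's inequality, the zero set of at most $n$ of the $g_t$ has at most $d^n$ components. Lowering the dimension of the components outside $X$ one step at a time, we obtain
$$X=V(g_{t_0},\dots,g_{t_n})\quad\text{for some }t_0,\dots,t_n\in\{1,\dots,sd^n\}.$$
We try all tuples. A tuple works exactly when $1\in(g_{t_0},\dots,g_{t_n},1-zf_i)$ for every $i$. The effective Nullstellensatz [Ko] bounds the degrees in such an identity by $(d+1)^{n+1}$. So each test is a linear system of size $d^{O(n^2)}$.

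For a quasi-projective variety $Z$ we use Jouanolou's device. The $(n+1)\times(n+1)$ matrices $\Pi$ with $\Pi^2=\Pi$ and trace $1$ form an affine variety. Sending $\Pi$ to its image makes it a $\mathbb C^n$-bundle over $\mathbb P^n$. Impose $f_1=\dots=f_r=0$ on every column of $\Pi$. As above, express the vanishing of $f_{r+1},\dots,f_s$ on all columns by $O(n^2)$ equations $h_i(\Pi)=0$. Then impose $\sum u_ih_i(\Pi)=1$, with new variables $u_i$.

The resulting affine variety involves $O(n^2)$ variables. It maps to $Z$ by a composite of two bundles with affine spaces as fibres, so it is homotopy equivalent to $Z$.

We may therefore assume that $X=V(f_0,\dots,f_n)\subset\mathbb C^n$, with the $f_i$ not all zero.

### 3.2. A rank formula

Let $Y=\mathbb P^n_x\times\mathbb P^n_y$ and $N=2n$. Set
$$F=\sum_i y_i\,x_0^d f_i(x/x_0),\qquad A=\operatorname{div}F,\qquad B=\operatorname{div}x_0,\qquad G=A+B.$$
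Put $Y^\circ=Y\setminus B=\mathbb C^n\times\mathbb P^n$, and let $\iota:U\to Y^\circ$ be the inclusion. The projection $Y^\circ\to\mathbb C^n$ is proper, and it makes $U$ a $\mathbb C^n$-bundle over $\mathbb C^n\setminus X$. Hence
$$H^{q+2n}(Y^\circ,\iota_!\mathbb C)\cong H^q(\mathbb C^n,X).\tag{1}$$

We will use forms with zeros along $A$ and poles along $B$. The next lemma bounds the required ratio of the two orders. Define functions on $Y$ by
$$a=\frac{|F|^2}{\|x\|^{2d}\|y\|^2},\qquad b=\frac{|x_0|^2}{\|x\|^2}.$$

**Lemma 6.** *There is an absolute integer constant $c$ such that $e=d^{cn}$ has the following property. Let $\gamma\ge e$ and $W_\delta=\{a<\delta b^\gamma\}$. Then*
$$\varinjlim_{\delta\to0}H^*(U\cap W_\delta)\longrightarrow\varinjlim_W H^*(U\cap W)$$
*is an isomorphism, where $W$ runs over the open neighbourhoods of $|A|\cap Y^\circ$ in $Y^\circ$.*

*Proof.* The map $(a,b):U\to(0,\infty)^2$ is smooth and proper. Lift it to the product of the unit spheres. Its critical points are then described, with Lagrange multipliers, by one sum of squares of degree $O(d)$ in $O(n)$ variables. By Sard's theorem and (Q), its critical values lie on a curve $Q(a,b)=0$ of degree less than $e$, for suitable $c$.

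Write $Q=a^\nu(q(b)+aQ_1(a,b))$ with $q\ne0$. Near $b=0$ we have $|q(b)|\ge\mathrm{const}\cdot b^{e-1}$. So for some $b_0\in(0,1)$, $Q$ has no zero on the contractible region $\{0<b<b_0,\ 0<a<b^e\}$. By Ehresmann's theorem, $(a,b)$ is a trivial fibration over this region.

Let $\delta\le1$. Call a positive continuous function $\rho$ on $(0,1]$ *$\delta$-admissible* if $\rho(b)\le\delta b^\gamma$, with equality for $b\ge b_0/2$. The homotopy
$$(a,b)\mapsto\big(a\,(\rho(b)/\delta b^\gamma)^u,\ b\big),\qquad 0\le u\le1,$$
is stationary for $b\ge b_0/2$, so the trivialization lifts it to $U\cap W_\delta$. It shows that $U\cap\{a<\rho(b)\}\subset U\cap W_\delta$ is a homotopy equivalence.

The function $b:Y^\circ\to(0,1]$ is proper. Therefore every $W$ contains $\{a<\rho_0(b)\}$ for some positive continuous $\rho_0$. For all small $\delta$, the function $\min(\rho_0,\delta b^\gamma)$ is $\delta$-admissible. Thus every class in the second limit comes from some $W_\delta$, and a class that dies on some $W$ dies on $W_\delta$ for small $\delta$. ∎

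For $i=0,1,2$, define
$$\Delta_i=(2N+1)(eB-A)+iNG=k_iB-m_iA.$$
Then $m_i>0$ and $k_i/m_i\ge e$.

**Proposition 7.** *For every $q$,*
$$\dim H^q(\mathbb C^n,X)=\operatorname{rank}\big(\mathbb H^{q+2n}(Y,C(\Delta_0))\to\mathbb H^{q+2n}(Y,C(\Delta_1))\big).$$

*Proof.* By Hironaka's theorem, choose $\pi$ so that the three ideals $\mathcal O(-m_iA)+\mathcal O(-k_iB)$ become invertible. The positive and negative parts of each $\pi^*\Delta_i$ then have disjoint supports. Put $\mathcal K_i=R\pi_*K(\Delta_i)$.

We claim that restriction is an isomorphism
$$\mathbb H^*(Y,\mathcal K_i)\xrightarrow{\ \sim\ }\mathbb H^*(Y^\circ,\mathcal K_i).\tag{2}$$
Compare the long exact sequences of Lemma 4 on $Y'$ and on $\pi^{-1}Y^\circ$. Both middle terms are $H^*(U)$.

The function $a^{m_i}/b^{k_i}$ extends to a continuous map $Y'\to[0,\infty]$ with zero set $E_-$. Since $Y'$ is compact, its sublevel sets form a basis of neighbourhoods of $E_-$. So the third term on $Y'$ is the first limit of Lemma 6, with $\gamma=k_i/m_i$. Over $Y^\circ$, the set $E_-$ is the preimage of $|A|$. As $\pi$ is proper, the third term there is the second limit. Lemma 6 and the five lemma give (2).

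Proposition 3 provides morphisms
$$\mathcal K_0\to C(\Delta_0)\to\mathcal K_1\to C(\Delta_1)\to\mathcal K_2,$$
in which $C(\Delta_0)\to C(\Delta_1)$ is the inclusion. By Lemma 4 and proper base change, $\mathcal K_i|_{Y^\circ}\simeq\iota_!\mathbb C$. Each composite $\mathcal K_i\to\mathcal K_{i+1}$ is the identity on $U$, and both complexes have zero stalks on $Y^\circ\setminus U$. So it is an isomorphism over $Y^\circ$. By (2), it induces an isomorphism on $\mathbb H^*(Y,-)$. Now apply (S), (2) and (1). ∎

### 3.3. Proof of Theorem 1

The Betti numbers of $X$ are determined by $H^*(\mathbb C^n,X)$. It remains to compute the ranks in Proposition 7.

Let $M=d^{O(n)}$ exceed the absolute values of the bidegrees of $\Delta_0$ and $\Delta_1$. For nonempty $I,J\subset\{0,\dots,n\}$, put $z_{IJ}=\prod_{k\in I}x_k\prod_{k\in J}y_k$. For $i=0,1$, consider the sheaves
$$\Omega^p_Y\big(\Delta_i+pG+(M+p)\operatorname{div}z_{IJ}\big).\tag{3}$$
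They form a triple complex under the exterior derivative and the two Čech differentials. For fixed $p$ they resolve $C(\Delta_i)^p$, because the Koszul complexes of $(x_k^{M+p})_k$ and $(y_k^{M+p})_k$ are exact on $Y$. The twists in (3) have positive bidegree, so these sheaves have no higher cohomology, by Bott vanishing and the Künneth formula. The total complex of their global sections therefore computes $\mathbb H^*(Y,C(\Delta_i))$, compatibly with the inclusion.

A global section of (3) is uniquely of the form
$$F^{m_i-p}\,x_0^{-k_i-p}\,z_{IJ}^{-M-p}\,\alpha .$$
Here $\alpha$ is a polynomial $p$-form on $\mathbb C^{2n+2}$ that is killed by contraction with both Euler fields, and the product has bidegree $(0,0)$. So $\alpha$ has degree $d^{O(n)}$, and there are $d^{O(n^2)}$ unknown coefficients in total.

On the numerators $\alpha$, the Čech maps are multiplications by monomials. The exterior derivative is given by the Leibniz rule, and the inclusion is multiplication by $(Fx_0)^N$. These maps and the two contractions have explicit integer matrices. For matrices $T$ and $T'$ with the same source,
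$$\dim T(\ker T')=\operatorname{rank}\binom{T}{T'}-\operatorname{rank}T'.$$
The rank on cohomology equals $\dim(\text{image of cycles}+\text{boundaries})-\dim(\text{boundaries})$. It is therefore a signed sum of four ranks of explicit block matrices of size $d^{O(n^2)}$. With §3.1, this gives the time bounds.

Products of polynomials and ranks of integer matrices are computable by uniform circuits of polylogarithmic depth (for ranks, see [Mu]). Hence they are computable in polylogarithmic space [Bo]. Our algorithm composes a bounded number of such stages, on data of size $(sd)^{n^{O(1)}}\tau^{O(1)}$, with the enumerations of §3.1. Recomputing intermediate bits on demand gives the space bound. ∎

## 4. Real algebraic sets

From now on, coefficients are in $\mathbb F_2$. After adding a dummy variable, assume $n\ge2$. Fix an even $D\ge4$ and put $\mu=(D-1)^n$. In this section, "polynomial" complexity means polynomial in $D^n$ and the input size.

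Let $\mathcal P$ be the space of complex polynomials
$$P=x_1^D+\dots+x_n^D+(\text{terms of degree}<D).$$
The partial derivatives of $P$ form a Gröbner basis. So the Jacobian algebra has as a basis the $\mu$ monomials with all exponents at most $D-2$. Let $\chi_P(t)$ be the characteristic polynomial of multiplication by $P$ on this algebra. Its roots are the critical values of $P$.

We compute $\chi_P$ in polynomial time by reducing the $D^{O(n)}$ monomials of degree at most $(n+1)D$, in order of degree. This also works if $P$ depends linearly on a parameter. Call $P$ *simple* if $\chi_P$ has distinct roots. Then $P$ has $\mu$ nondegenerate critical points with distinct values.

These polynomials are tame, and after rescaling they are small deformations of the Fermat singularity. So Picard–Lefschetz theory applies to them [AGV, Chs. 1–2; Bro]. We use the following facts for simple $P$.

- A path from a critical value to a regular base point, through regular values, determines a thimble $\Gamma$. Its boundary $\delta$ is a vanishing cycle in the base fibre. These vary continuously with $P$ and the path.
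- The homology of the preimage of a disc, relative to the base fibre, is concentrated in degree $n$. The thimbles along disjoint paths from the critical values in the disc form a basis.
- Pushing a path across another critical value changes $\Gamma$ by $\langle\delta,\delta'\rangle\Gamma'$ and $\delta$ by $\langle\delta,\delta'\rangle\delta'$. Here $\Gamma'$ and $\delta'$ belong to the crossed value and follow the rest of the path to the base point. The intersection form is symmetric, and $\langle\delta,\delta\rangle=0$.

As standard paths, take the rays of argument $\pi-\varepsilon$ issuing from the critical values, for small $\varepsilon>0$. Identify all fibres over a far left half-plane. From bottom to top, the rays are ordered lexicographically by $(\operatorname{Im}c,\operatorname{Re}c)$. Let $I(P)=(\langle\delta_i,\delta_j\rangle)$ be the resulting matrix, indexed by the critical values.

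**Lemma 8.** *For simple $P\in\mathcal P$ with rational coefficients, $I(P)$ is computable in polynomial time.*

*Proof.* **A starting polynomial.** Let $\kappa=2+\sqrt{-1}$ and $p(x)=x^D-D\kappa^{D-1}x$. The critical values of $p$ are $-(D-1)\kappa^D\zeta$, where $\zeta^{D-1}=1$. They have distinct imaginary parts, because $\arg\kappa\notin\pi\mathbb Q$. By root separation bounds, we can choose an integer $M$ of polynomial bit size so large that the $\mu$ critical values of
$$P_0=\sum_{k=1}^nM^{kD}p(x_k/M^k)$$
also have distinct imaginary parts.

For a polynomial with this property, let $\Gamma_i$ and $\Gamma_i^\varepsilon$ be the unbounded thimbles over the rays from $c_i$ of arguments $\pi$ and $\pi-\varepsilon$. Put $\Lambda_{ij}=\Gamma_i\cdot\Gamma_j^\varepsilon$. For $i=j$, the thimbles meet only at the critical point, transversally, so $\Lambda_{ii}=1$. If $\operatorname{Im}c_j<\operatorname{Im}c_i$, the rays cross once, far to the left, and $\Lambda_{ij}=\langle\delta_i,\delta_j\rangle$. In the remaining case the rays are disjoint. Thus $I=\Lambda+\Lambda^{T}$.

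The thimble over a ray of argument $\theta$ is an unstable manifold of the Euclidean gradient of $\operatorname{Re}(e^{-\sqrt{-1}\theta}P)$. For a sum in separate variables, it is the product of the thimbles of the summands. This gives the Sebastiani–Thom formula $\Lambda(P_0)=\Lambda(p)^{\otimes n}$. We compute $\Lambda(p)$ by following the roots of $p(x)=t$ along the rays, using (F).

**Deformation.** The discriminant of $\chi_{(1-z)P_0+zP}$ is a polynomial in $z$ of degree $D^{O(n)}$, and it is nonzero at $0$ and $1$. The arcs
$$z=u+\sqrt{-1}\,k\,u(1-u),\qquad 0\le u\le1,\quad k=0,1,2,\dots,$$
have disjoint interiors. So we can find one, with $k\le D^{O(n)}$, that avoids all roots of the discriminant.

Along this arc the critical values are distinct real-analytic functions $c_i(u)$. Their graphs are the components of a semialgebraic curve in $\mathbb R^3$ of degree $D^{O(n)}$. Their imaginary parts are distinct at $u=0$, so coincidences of imaginary parts occur at only finitely many $u$. By (F), we compute in polynomial time these exceptional parameters, the order of the real parts at each of them, and the lexicographic order of the $c_i(u)$ at and between them.

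Between exceptional parameters, the matrix $I$ is constant. In passing between an exceptional parameter and an adjacent interval, only values with equal imaginary part at that parameter change order. These have distinct real parts. A small vertical isotopy of the plane therefore turns one order into the other by at most $\mu^2$ exchanges of adjacent values, which we find by sorting.

An exchange with $\operatorname{Re}c_i<\operatorname{Re}c_j$ pushes the ray of $c_j$ across $c_i$. It replaces $\delta_j$ by $\delta_j+\langle\delta_j,\delta_i\rangle\delta_i$ and leaves the other cycles unchanged. So polynomially many row and column operations over $\mathbb F_2$ transform $I(P_0)$ into $I(P)$. ∎

**Lemma 9.** *Let $P\in\mathcal P$ be real and simple, let $t$ be a real regular value, and let $c_1<\dots<c_k$ be the real critical values below $t$. Let $N_k$ be the strictly upper triangular $k\times k$ matrix with entries $\langle\delta_i,\delta_j\rangle$ for $i<j$, taken from $I(P)$. Then*
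$$\sum_qb_q(\{x\in\mathbb R^n:P(x)\le t\})=k-2\operatorname{rank}N_k.$$

*Proof.* Choose $t_-<t$ below $\min_{\mathbb R^n}P$ and to the left of all critical values. Let $\Pi=[t_-,t]\times[-\eta,\eta]\subset\mathbb C$ be so thin that its only critical values are $c_1,\dots,c_k$. Put $Z=P^{-1}(\Pi)$ and $Z_0=P^{-1}(t_-)$. The homology $V$ of $(Z,Z_0)$ lies in degree $n$. It has a basis of thimbles $\Gamma_j$ along paths in the upper half of $\Pi$, and $\partial\Gamma_j=\delta_j$.

Complex conjugation $\sigma$ acts on $(Z,Z_0)$. It sends $\Gamma_j$ to the thimble along the conjugate path. Push the upper path of $c_j$ down across $c_1,c_2,\dots,c_{j-1}$, in that order. At the crossing of $c_i$, the part of the path coming from $c_j$ is still above the axis, so the intersection number is $\langle\delta_i,\delta_j\rangle$. The part leading to $t_-$ is already below the axis, so the thimble added is $\sigma\Gamma_i$. Hence
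$$\Gamma_j=\sigma\Gamma_j+\sum_{i<j}\langle\delta_i,\delta_j\rangle\,\sigma\Gamma_i.$$
Applying $\sigma$ shows that $\sigma=1+N_k$ on $V$.

The fixed pair of $\sigma$ is $(\{P\le t\}\cap\mathbb R^n,\emptyset)$. The Smith–Borel localization theorem [Bre, Ch. VII] says that restriction to the fixed pair is an isomorphism on $H^m_{\mathbb Z/2}$ for large $m$. For the fixed pair, this group has dimension $\sum_q b_q$. For $(Z,Z_0)$, the Borel spectral sequence has one row, so the group is $H^{m-n}(\mathbb Z/2,V^*)$. This is $\ker(1+\sigma)/\operatorname{im}(1+\sigma)$ on $V^*$, which has dimension $k-2\operatorname{rank}N_k$. ∎

**Proposition 10.** *Let $P\in\mathcal P$ have rational coefficients, and let $R\in\mathbb Q$ satisfy $\chi_P(R)\ne0$. All Betti numbers of $\{P\le R\}\subset\mathbb R^n$ are computable in polynomial time.*

*Proof.* The construction of $P_0$ with $\kappa=1$ and large $M$ gives a simple rational polynomial $P_*$. Put $P_v=(1-v)P+vP_*$. The discriminant of $\chi_{P_v}$ and the value $\chi_{P_v}(R)$ are nonzero polynomials in $v$. By Cauchy's bound, choose a rational $v>0$ of polynomial bit size below the moduli of all their nonzero roots. Then $P_v$ is simple, and $\{P_v\le R\}$ is isotopic to $\{P\le R\}$. So we may assume that $P$ is simple.

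The real critical values now correspond to the real critical points. Also, $P$ generates the Jacobian algebra. Linear algebra thus expresses the coordinates of each critical point as polynomials in its critical value. The signs of the coefficients of the Hessian's characteristic polynomial then give the Morse index, by Descartes' rule.

Passing a real critical value of index $q$ attaches a $q$-cell to the sublevel set. Either $b_q$ increases by one or $b_{q-1}$ decreases by one. Lemmas 8 and 9 give the total Betti number before and after, so they decide which case occurs. Starting from the empty set, we obtain every $b_q$ at level $R$. ∎

**Proof of Theorem 2(1).** Let $S$ be the real zero set of $f_1,\dots,f_s$. Take $D=2d+2$ and put
$$P_\lambda=\sum x_i^D+\lambda\sum f_i^2,\qquad T(\lambda,t)=\{P_\lambda\le t\},\qquad S_t=S\cap\Big\{\sum x_i^D\le t\Big\}.$$
As $\lambda\to\infty$, the compact sets $T(\lambda,t)$ decrease to $S_t$. By continuity of Čech cohomology, $H^*(S_t)=\varinjlim_\lambda H^*(T(\lambda,t))$.

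Compute $\chi(\lambda,t)=\chi_{P_\lambda}(t)$, and let $\ell(t)\neq0$ be its leading coefficient in $\lambda$. Choose a positive integer $R$ above the real roots of $\ell$. Then choose a positive integer $\lambda_0$ above the real roots of $\chi(\lambda,R)$. Both can be taken of polynomial bit size.

Fix $R'>R$. For large $\lambda$, the polynomial $\chi(\lambda,\cdot)$ has no root in $[R,R']$, so $T(\lambda,R)\subset T(\lambda,R')$ is a homotopy equivalence. In the limit, $S_R\subset S_{R'}$ is a homology isomorphism. Hence $H_*(S)\cong H_*(S_R)$.

For all $\lambda\ge\lambda_0$, the number $R$ is a regular value of $P_\lambda$. By Ehresmann's theorem and (N), $H^*(S_R)\cong H^*(T(\lambda_0,R))$. Now apply Proposition 10. ∎

## 5. Semialgebraic sets

We prove Theorem 2(2). Call a quantity *moderate* if it is at most $L^{n^{O(1)}}$.

**Step 1: compact models.** List the realizable sign conditions whose union is $S$. This takes moderate time [BPR, Ch. 13]. Define $S_{\delta,\varepsilon}$ by replacing $f>0$, $f<0$ and $f=0$ in each of them by $f\ge\delta$, $f\le-\delta$ and $|f|\le\varepsilon$, and adding the condition $\delta\|x\|^2\le1$. Gabrielov and Vorobjov [GV, Thm. 1.10] prove that
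$$T=\bigcup_{l=0}^{n+1}S_{\delta_l,\varepsilon_l}\ \simeq\ S\qquad\text{for }0<\varepsilon_0\ll\delta_0\ll\dots\ll\varepsilon_{n+1}\ll\delta_{n+1}\ll1.$$

Write $T=\bigcup_\alpha\bigcap_{i\in I_\alpha}\{g_i\le0\}$. Here the indices $\alpha$ and $i$ are positive integers at most $J$, and $J$ is moderate. Relax each inequality to
$$g_i\le w(i):=w_0+w_1i+\dots+w_ni^n,\qquad 0<w_0\ll\dots\ll w_n\ll\varepsilon_0.$$
Introduce $w_n,\dots,w_0$ one at a time. Each step replaces a compact set by a small member of a nested compact semialgebraic family shrinking to it. By Hardt triviality, (N) and Čech continuity, the homology does not change. Write $\xi=(\xi_1,\dots,\xi_\nu)=(w_0,\dots,\delta_{n+1})$ for all $\nu=O(n)$ parameters, and $T(\xi)$ for the relaxed set.

Call $\xi$ *bad* if some family of at most $n+1$ of the hypersurfaces $g_i=w(i)$ has a common real point where the gradients are dependent. Any $n+1$ of the values $w(i)$ vary independently, by the Vandermonde determinant. So the bad set has measure zero, by Sard's theorem. By (Q), applied to each family, it lies in the zero set of a nonzero $Q\in\mathbb Z[\xi]$ of moderate degree and bit size.

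Using these bounds, choose a moderate $K>\deg Q$ such that $2^K$ exceeds the sum of the absolute values of the coefficients of $Q$. On the connected region
$$\mathcal R=\{0<\xi_\nu<2^{-K},\quad 0<\xi_k<\xi_{k+1}^K\ \text{ for }k<\nu\},$$
the lexicographically least monomial of $Q$ dominates the others, so $Q\ne0$. By Thom's first isotopy lemma, the sets $T(\xi)$ form a locally trivial family over $\mathcal R$. Since $\mathcal R$ contains points satisfying all the conditions $\ll$, every such $T(\xi)$ has the homology of $S$.

Fix rationals $u,\xi_2,\dots,\xi_\nu$ of moderate bit size with $(3u,\xi_2,\dots,\xi_\nu)\in\mathcal R$. Absorb the fixed terms of $w(i)$ into $g_i$, and put
$$T_v=\bigcup_\alpha\bigcap_{i\in I_\alpha}\{g_i\le v\}.$$
By (N), the inclusions $T_u\subset T_{2u}\subset T_{3u}$ are homotopy equivalences. These sets lie in a closed ball $\mathbb B$ whose radius has moderate bit size.

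**Step 2: separating polynomials.** Choose a moderate $k$ with $2^{-k}\le u/2$ and $|g_i|+3u\le2^k$ on $\mathbb B$. Choose the least $l$ with $9^l>2J$. Following Newman [Ne], put
$$q(t)=\prod_{m=-k}^{k}(t+2^m),\qquad\theta(t)=\frac{q(t)^{2l}}{q(t)^{2l}+q(-t)^{2l}}\in[0,1].$$
The denominator is positive on $\mathbb R$. For $2^{-k}\le t\le2^k$, every factor of $|q(-t)/q(t)|$ is at most $1$, and some factor is at most $1/3$. Hence $\theta(-t)=1-\theta(t)\le9^{-l}$ in this range.

For $v=u$ and $v=2u$, it follows that
$$\sum_\alpha\prod_{i\in I_\alpha}\theta(v+u/2-g_i)-\tfrac12$$
is positive on $T_v$ and negative on $\mathbb B\setminus T_{v+u}$. Clearing the positive denominators gives polynomials $h_1,h_2$ of moderate degree and bit size, computable in moderate time. The sets $A_i=\mathbb B\cap\{h_i\ge0\}$ satisfy
$$T_u\subset A_1\subset T_{2u}\subset A_2\subset T_{3u}.$$
By (S), $b_q(S)$ equals the rank $r_q$ of $H_q(A_1)\to H_q(A_2)$.

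**Step 3: reduction to algebraic sets.** Let
$$A_3=\{(x,y)\in A_2\times\mathbb R:\ y^2+h_1(x)\ge0\}.$$
Its halves $y\ge0$ and $y\le0$ each project to $A_2$ by a homotopy equivalence, and they meet in $A_1\times\{0\}$. The Mayer–Vietoris sequence gives
$$b_q(A_3)=2b_q(A_2)-r_q+b_{q-1}(A_1)-r_{q-1}.$$
So the Betti numbers of $A_1,A_2,A_3$ in degrees at most $n$ determine $r_0,\dots,r_n$.

Each $A_i$ is defined by at most three weak inequalities. Replace each inequality $h\ge0$ by the equation $h=\|z\|^2$, with its own new variables $z\in\mathbb R^{n+3}$. The resulting algebraic set maps properly onto $A_i$, and the fibres are products of points and $(n+2)$-spheres. By the Vietoris–Begle theorem, it has the same cohomology as $A_i$ in degrees at most $n$. It involves $O(n)$ variables and has moderate degree and bit size. Theorem 2(1) computes its Betti numbers in moderate time. ∎
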